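\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\tp}{\mathsf{t}}
\newcommand{\hG}{\hat G}
\newcommand{\bG}{\bar G}
\newcommand{\tG}{\tilde G}

\begin{document}

\title[Wigner's band matrices]
{GOE statistics for Wigner's band matrices with an equidistant diagonal}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Add to the infinite diagonal matrix with entries $j\in\mathbb{Z}$ a real
symmetric Gaussian band matrix of width $b$ with entries of size $v$. This is
the Gaussian form of the model introduced by Wigner in 1955. It has been
conjectured that the eigenvalues have GOE statistics, and that the
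eigenvectors fill the energy shell, when $1\ll v\ll b^{3/2}$. We prove that
the spectrum converges to the GOE sine process for
$b^{\varepsilon}\le v\le b^{3/2-\varepsilon}$. If moreover
$v\ge\sqrt b\log b$, the individual eigenvectors have a semicircular profile.
The proof replaces some diagonal blocks by absorbers and shows that restoring
a block acts on the conductances between the absorbers as a star-mesh
transformation.
\end{abstract}

\maketitle

\section{Introduction}

A conjecture from the theory of quantum chaos, \cite{WFL}, \cite{FLW},
\cite{CCGI1}, \cite{CCGI2}, describes what happens to a ladder of equidistant
levels when each level is coupled to its $2b$ nearest neighbours by random
matrix elements of size $v$. The model goes back to Wigner, \cite{Wi}, who
used entries $\pm v$ and computed the average shape of an eigenvector. For
$1\ll v\ll\sqrt b$ the shape is a Lorentzian of width about $v^2$, and for
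$v\gg\sqrt b$ it is a semicircle of width about $v\sqrt b$. The set of sites
which carries this profile is called the {\it energy shell}. A band matrix
has localization length of order $b^2$, so a single eigenvector should fill
the shell as long as the {\it ergodicity parameter}
$b^2/(v\sqrt b)=b^{3/2}/v$ is large. The conjecture, which is supported by
numerical experiments, is that for
\begin{equation}\label{1.1}
1\ll v\ll b^{3/2}
\end{equation}
the eigenvectors are ergodic in this sense and the eigenvalues have the
local statistics of the Gaussian orthogonal ensemble (GOE). For $v\gg b^{3/2}$
one expects localization inside the shell and Poisson statistics.

Much is now known about $N\times N$ band matrices without the growing
diagonal. Bulk universality was proved for $b$ of order $N$ in \cite{BEYY}.
Delocalization and universality for $b\ge N^{1/2+\varepsilon}$ are due to Yau
and Yin, \cite{YY}, and for general entries and variance profiles to Erd\H os
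and Riabov, \cite{ER}. The critical window of a block model is described in
\cite{GR}, and the localized side in \cite{Dr}, \cite{FZ}. Inhomogeneous
matrices of mean field type are treated for example in \cite{AEK}, and
diagonal matrices perturbed by a full GOE matrix in \cite{LSY}. These results
do not cover Wigner's model. In \cite{YY} and \cite{ER} the energy lies in the
bulk of the local density of states at every site. In Wigner's model every
energy is a bulk energy inside its shell, an edge energy at the two ends of
the shell, and outside the local spectrum on the rest of the line.

In this paper we prove the conjectured GOE statistics for Gaussian entries in
the range (\ref{1.1}), up to an arbitrarily small power of $b$ at each end,
and the ergodicity of the eigenvectors in the semicircular regime. We do not
treat the localized side, or entries $\pm v$.

The method needs no local information about the ends of the shell. We replace
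a few diagonal blocks by absorbing potentials, and regard the squared
transmission amplitudes between them as the conductances of an electrical
network. Restoring a block turns out to eliminate its node from the network.
Repeated bisection then gives the series law for resistances, and the total
resistance of the shell is at most $vb^{-3/2}$, up to small losses.

The absorbers are a version of B\"uttiker's voltage probes, \cite{Bu}. To
restore a block we run a matrix Brownian motion while the absorber is reduced,
as in the method of characteristics, see e.g. \cite{SW}, \cite{YY}. The
principle that quantum ergodicity leads to universality for band matrices comes
from \cite{BEYY}. The one deep result that we use is the theorem of Landon,
Sosoe and Yau, \cite{LSY}, on Dyson's Brownian motion.

\section{The model and the results}
\subsection{The model}

Let $K$ be the operator $Ke_j=je_j$ on $\ell^2(\mathbb{Z})$. Let
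$V_{ij}=V_{ji}$ be centred real Gaussian variables, independent for $i\le j$,
with variance $v^2(1+\delta_{ij})$ if $|i-j|\le b$, and $V_{ij}=0$ otherwise.
Set
\begin{equation}\label{2.1}
H=K+V,\qquad \ell=v\sqrt{2b+1}.
\end{equation}
Almost surely $V(K+\ii)^{-1}$ is Hilbert-Schmidt. Hence $H$ is self-adjoint on
the domain of $K$ and has a Hilbert-Schmidt resolvent. A shift of the sites by
$k$ turns $H$ into an operator with the law of $H+k$. The eigenvalue process
is therefore invariant under integer translations. If $\nu$ is the expected
spectral measure of $e_0$, the expected eigenvalue measure is the sum of the
integer translates of $\nu$. It has mass one per period, and so
\begin{equation}\label{2.2}
\E\Tr f(H)=\int f\,dx+O\Big(\int|f'|\,dx\Big).
\end{equation}
In particular the spectrum needs no unfolding.

Throughout the paper $\varepsilon\in(0,1/2)$ is fixed, $b\to\infty$, and
$v=v(b)$ satisfies
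\begin{equation}\label{2.3}
b^{\varepsilon}\le v\le b^{3/2-\varepsilon}.
\end{equation}
The operator, Hilbert-Schmidt and trace norms are $\|\cdot\|$, $\|\cdot\|_2$
and $\|\cdot\|_1$. A $\mathrm{GOE}(\tau)$ matrix is a real symmetric centred
Gaussian matrix with independent entries of variance $\tau(1+\delta_{ij})$.

\subsection{Eigenvalues and eigenvectors}

By the GOE sine process we mean the limit of the GOE eigenvalues near the
origin, scaled to have density one.

\begin{theorem}\label{thm1}
Under (\ref{2.3}) the point process of eigenvalues of $H$ converges in
distribution to the GOE sine process.
\end{theorem}

The proof is in section 5.

\begin{theorem}\label{thm2}
Assume (\ref{2.3}) and $v\ge\sqrt b\log b$. For every bounded interval $I$ and
every bounded continuous function $f$,
\begin{equation}
\sup_{u}\Big|\sum_j f(j/\ell)|u(j)|^2-
\frac1{2\pi}\int_{-2}^2f(x)\sqrt{4-x^2}\,dx\Big|\to0
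\notag
\end{equation}
in probability, where $u$ runs over the normalized eigenvectors of $H$ with
eigenvalue in $I$.
\end{theorem}

This is proved in section 4.

\subsection{Open blocks}

Let $w$ be the largest odd integer $\le\frac12\min(b,v^2)$. Let $P_a$ be the
projection onto the block $B_a=\{j:|j-aw|<w/2\}$, $a\in\mathbb{Z}$. Then
$P_aVP_a$ is a $\mathrm{GOE}(v^2)$ matrix. Suppose that we are given numbers
$m_a$ with $\rho_a=\im m_a>0$. To {\it open} the block $a$ means to replace
$P_aVP_a$ by $-v^2m_aP_a$. If $A$ is the set of open blocks and $\eta=\im z>0$,
we put
\begin{equation}
G_A=\Big(H-\sum_{a\in A}(P_aVP_a+v^2m_aP_a)-z\Big)^{-1}.
\notag
\end{equation}
This operator equals its transpose. The absorption in the block $a$ is
$Y_a=v^2\rho_aP_a$. We introduce one more node $\partial$, with
$Y_\partial=\eta I$. With $Y=\sum_{x\in A\cup\{\partial\}}Y_x$ we have
\begin{equation}\label{ward}
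\im G_A=G_A^*YG_A,\qquad \|Y^{1/2}G_AY^{1/2}\|\le1.
\end{equation}
The {\it conductance} between $x,y\in A\cup\{\partial\}$ is
\begin{equation}
c_A(x,y)=c_A(y,x)=\|Y_x^{1/2}G_AY_y^{1/2}\|_2^2.
\notag
\end{equation}

In the next three theorems the estimates are uniform in the blocks, in $A$,
and in $z$ in a bounded subset of $\{\im z\ge1\}$. The first one says that the
$m_a$ can be chosen self-consistently. We write
$m_{sc}(E)=(-E+\ii\sqrt{4-E^2})/2$.

\begin{theorem}\label{thm3}
There are deterministic $n\ge2$, $\gamma\in(0,1]$, $\delta\ge w^{-1/2}$ and
$m_a$, $|a|\le n$, depending on $b$ and $v$, which satisfy
\begin{gather}
n\le wb^{-\varepsilon+o(1)},\qquad \gamma=b^{-o(1)},\qquad
\delta\gamma^{-4}\log^2n\to0,\label{par1}\\
\rho_a\ge\gamma\sqrt w/v,\qquad \sum_{|a|\le n}\rho_a\to\pi,\qquad
\re m_0=0,\label{par2}
\end{gather}
and have the following property. Let $k_*=\lceil\log_22n\rceil$. If
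$A\subseteq\{-n,\dots,n\}$ and $|A|\le k_*+2$, then with probability
$1-o(n^{-2})$,
\begin{align}
|\Tr P_aG_A-m_a|&\le\delta\rho_a &&\text{for }a\in A,\label{open1}\\
c_A(a,a+1)&\ge c\gamma^6w &&\text{for }a,a+1\in A.\label{open2}
\end{align}
If $v\ge\sqrt b\log b$, then $m_a=(w/\ell)\,m_{sc}(-aw/\ell)$.
\end{theorem}

The proof is postponed to section 6. From now on we use these $m_a$. The
next theorem describes what happens when a block is closed again.

\begin{theorem}\label{thm4}
Let $a\in A$, condition on $G_A$, and assume that (\ref{open1}) holds for this
$a$. Let $v^2(1-w^{-3/4})\le\tau\le v^2$. Let $G'$ be obtained from $G_A$ by
replacing the absorber $-v^2m_aP_a$ with an independent $\mathrm{GOE}(\tau)$
matrix on $B_a$, and let $c'$ denote the conductances of $G'$. Put $c=c_A$ and
\begin{equation}
\kappa=\sum_{x\ne a}c(a,x),\qquad \theta=\kappa^{-1/8}+\delta\gamma^{-2}.
\notag
\end{equation}
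If $\kappa$ and $b$ are large, then with probability at least
$1-C|A|^2\exp(-\kappa^{1/30})$, for all $x,y\ne a$, not necessarily distinct,
\begin{gather}
\Tr P_aG'=m_a+O(\theta)\rho_a,\qquad
\|P_aG'P_a\|_2^2\le(1+C\theta)\rho_a^2/\kappa,\label{cl1}\\
\|P_a(\im G')P_a\|_2^2\le(1+C\theta)\rho_a^2/(2\kappa)+\rho_a^2w^{-1/2},
\label{cl2}\\
\|Y_x^{1/2}G'P_a\|_2^2=(1+O(\theta))\rho_ac(a,x)/\kappa,\label{cl3}\\
\Big|c'(x,y)-c(x,y)-\frac{c(a,x)c(a,y)}{\kappa}\Big|
\le C\theta\big[c(x,y)+\min(c(a,x),c(a,y))\big].\label{cl4}
\end{gather}
\end{theorem}

For $\tau=v^2$ we can take $G'=G_{A\setminus\{a\}}$, and (\ref{cl4}) is the
star-mesh transformation. No factor $\log b$ multiplies $\kappa^{-1/8}$, so
the theorem can be used with a large constant $\kappa$. From the last two
theorems we deduce that a single open block is coupled to almost all
eigenvectors at the given energy.

\begin{theorem}\label{thm5}
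For each $|a|\le n$ we have $c_{\{a\}}(a,\partial)\ge(1-o(1))\pi\eta$ with
probability $1-o(1)$.
\end{theorem}

Theorems \ref{thm4} and \ref{thm5} are proved in the next section.

\section{Computation of the conductances}

We denote by $W_t$ a symmetric matrix Brownian motion on a block, such that
$W_t$ is $\mathrm{GOE}(t)$. Its It\^o rule is
$dW\,X\,dW=(\Tr X+X^\tp)\,dt$, and $\Tr(X\,dW)$ has quadratic variation at
most $2\|X\|_2^2\,dt$.

\begin{proof}[Proof of theorem \ref{thm4}]
Write $P=P_a$. For each resolvent $G$ that occurs below let
\begin{equation}
\hG=PGP,\quad \sigma=\|\hG\|,\quad F=\|\hG\|_2^2,\quad
X_x=Y_x^{1/2}GP,\quad I_x=\|X_x\|_2^2,
\notag
\end{equation}
where $x\neq a$. If the absorber on $B_a$ is $-\omega P$, then (\ref{ward})
gives
\begin{equation}\label{3.1}
F\im\omega+\sum_xI_x=\im\Tr\hG,\qquad \sigma\le1/\im\omega,\qquad
\|X_x\|^2\le\sigma.
\end{equation}
Put $I_{xy}=\min(I_x,I_y)$ and $N=Y_x^{1/2}GY_y^{1/2}$. The last bound in
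(\ref{3.1}) implies that, for every matrix $\Delta$ on $B_a$,
\begin{equation}\label{3.2}
\begin{gathered}
2|\Tr N^*X_x\Delta X_y^\tp|\le\|\Delta\|(\sigma\|N\|_2^2+I_{xy}),\\
\|X_y^\tp N^*X_x\|_2^2\le\sigma I_{xy}\|N\|_2^2.
\end{gathered}
\end{equation}
We also have
\begin{equation}\label{3.3}
\re\Tr\hG^2=F-2\|\im\hG\|_2^2\le F-2(\im\Tr\hG)^2/w.
\end{equation}

{\it Step 1: adjusting the absorber.} Regard $G$ as a function of $\omega$ near
$\omega_0=v^2m_a$, and let $f(\omega)=\omega-\tau\Tr\hG$. By (\ref{open1}) and
(\ref{3.1}), $|m_a|\le2\gamma^{-2}\rho_a$, and hence
$|f(\omega_0)|\le2\delta\im\omega_0$. By (\ref{3.1}) and (\ref{3.3}),
\begin{equation}
\re f'(\omega_0)=1-\tau\re\Tr\hG^2
\ge-\delta+2\tau(1-\delta)^2\rho_a^2/w\ge\gamma^2.
\notag
\end{equation}
Since $\hG(\omega)=\hG(\omega_0)(1-(\omega-\omega_0)\hG(\omega_0))^{-1}$, we
have $|f''|\le2\tau\sigma F\le C/\im\omega_0$ for
$|\omega-\omega_0|\le\frac12\im\omega_0$. As $\delta\gamma^{-4}\to0$, Rouch\'e's
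theorem gives a zero $\tau m$ of $f$ within distance
$8\delta\gamma^{-2}\im\omega_0$ of $\omega_0$. Along the segment from
$\omega_0$ to $\tau m$ we have $dG=GPG\,d\omega$, so by (\ref{3.2})
\begin{equation}
|dI_x|\le2\sigma I_x|d\omega|,\qquad
|dc(x,y)|\le(\sigma c(x,y)+I_{xy})|d\omega|.
\notag
\end{equation}
The resulting changes of the conductances, and the difference $m-m_a$, are
covered by the term $\delta\gamma^{-2}$ in $\theta$. We may thus assume that
the absorber is $-\tau mP$ with $m=\Tr\hG$ exactly.

Multiply $G^{-1}$ and all $Y_x$ by $\im m$. This leaves the conductances
unchanged, multiplies $\tau$ by $(\im m)^2$, and makes $\im m=1$. In the new
units $1/w\le F\le1/\tau$ and $\tau\ge\gamma^2w/2$. Thus
$\tau\le w\le\tau^{1.01}$.

{\it Step 2: the flow.} For $0\le t\le\tau$ put $s=\tau-t$, and let $G=G_t$
have $W_t-smP$ in the place of the absorber. Then $G_\tau=G'$. With
$\xi=\Tr\hG-m$ and $\Delta=\xi P+\hG$, It\^o's formula gives
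\begin{equation}\label{3.4}
dG=-G\,dW\,G+G\Delta G\,dt.
\end{equation}
Each of $X=X_x$ and $X=\hG$ satisfies $dX=-X\,dW\,\hG+X\Delta\hG\,dt$. Hence
$\log\|X\|_2^2$ has drift $F+O(\sigma(\sigma+|\xi|))$, and the main term $F$
cancels in $\log(I_x/F)$. (An $X_x$ which vanishes at $t=0$ vanishes for all
$t$ and can be ignored.)

Let $\alpha_t=\Tr\hG^2$, $k_t=1-t\alpha_0$, $\bar\alpha_t=\alpha_0/k_t$ and
$e=\alpha-\bar\alpha$. Note that $d\bar\alpha=\bar\alpha^2dt$. From
(\ref{3.4}) we obtain the following table.
\begin{equation}
\begin{array}{c|c|c}
&\text{drift}&\text{rate of quadratic variation}\\ \hline
\log(I_x/F)&O(\sigma(\sigma+|\xi|))&O(\sigma^2)\\
\xi&\bar\alpha\xi+O(|e\xi|+\sigma F)&O(\sigma^2F)\\
e&2\bar\alpha e+O(|e|^2+\sigma F(\sigma+|\xi|))&O(\sigma^2F^2)
\end{array}
\notag
\end{equation}
The linear terms disappear if we consider $k_t\xi$ and $k_t^2e$. By
(\ref{3.3}), $\re k_t\ge1-t/\tau+t/w\ge\tau/w$. Therefore
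\begin{equation}\label{3.5}
|\bar\alpha_t|\le w/\tau^2\le\tau^{-0.99},\qquad
|k_{t'}/k_t|\le1+|t-t'|^{0.01}.
\end{equation}

Let $q_x$ be the value of $I_x/F$ at $t=0$, let $q=\sum_xq_x$, and put
$u=s+q$. By (\ref{3.1}),
\begin{equation}\label{3.6}
c(a,x)=\frac{\tau q_x}{\tau+q},\qquad \kappa=\frac{\tau q}{\tau+q}\le q.
\end{equation}
Stop the flow when equality first occurs in one of the bounds
\begin{equation}\label{3.7}
|\log(I_x/(q_xF))|\le u^{-1/8},\qquad |\xi|\le u^{-1/4},\qquad
|e|\le u^{-9/8}.
\end{equation}
Until then (\ref{3.1}) gives
\begin{equation}\label{3.8}
F=\frac{1+O(u^{-1/8})}u,\qquad
\sigma\le\min\Big(\sqrt F,\frac1s\Big)\le\frac C{s+\sqrt q}\le Cu^{-1/2}.
\end{equation}
Consequently, when we integrate over the times at which $u\ge U\ge q$,
\begin{equation}\label{3.9}
\int\sigma^2dt\le CU^{-1/2},\qquad
\int\sigma u^{-p}dt\le C_pU^{-p}\log U\quad(p>0).
\end{equation}
The three $O$-terms in the drift column thus have integrals of order
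$U^{-1/4}\log U$, $U^{-3/8}$ and $U^{-5/4}\log U$. The square roots of the
three quadratic variations are of order $U^{-1/4}$, $U^{-3/4}$ and $U^{-5/4}$.
Each is at most $CU^{-1/8}\log U$ times the corresponding bound in
(\ref{3.7}).

Now take $U=2^jq$, $j\ge0$, and consider the times with $U\le u\le2U$. We
normalize the integrating factors $k_t$ and $k_t^2$ at the time when $u=U$. By
(\ref{3.5}) they cost altogether a factor $CU^{0.04}$ in these estimates. By
the exponential martingale inequality, the maximum of each stopped martingale
exceeds $U^{0.02}$ times the square root of the bound on its quadratic
variation with probability at most $C\exp(-cU^{0.04})$. Since $0.06<1/8$, a sum
over $j$ and $x$ shows that, with the probability stated in the theorem, the
flow is never stopped.

At $t=\tau$ we have $u=q$. Then (\ref{cl1}) and (\ref{cl3}) follow from
(\ref{3.6})--(\ref{3.8}). We get (\ref{cl2}) from
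$2\|\im\hG\|_2^2=F-\re(\bar\alpha+e)$ and (\ref{3.5}).

{\it Step 3: the other conductances.} By (\ref{3.4}) and (\ref{3.2}) the
process $c_t=\|N\|_2^2$ has drift
\begin{equation}
I_xI_y+O\big(u^{-1/4}(\sigma c_t+I_{xy})\big),
\notag
\end{equation}
and its rate of quadratic variation is $O(\sigma I_{xy}c_t)$. Put
$\mu=\min(c(a,x),c(a,y))$. By (\ref{3.6})--(\ref{3.8}),
$\int_0^\tau I_{xy}\,dt\le C\mu$ and
\begin{equation}
\int_0^\tau I_xI_y\,dt=(1+O(q^{-1/8}))\frac{q_xq_y\tau}{q(\tau+q)}
=(1+O(q^{-1/8}))\frac{c(a,x)c(a,y)}\kappa.
\notag
\end{equation}
The last fraction is at most $\mu$. Stop also if $c_t$ reaches $3(c_0+\mu)$.
Then the error in the drift integrates to $O(q^{-1/4}\log q)(c_0+\mu)$, and the
quadratic variation is $O(q^{-1/2})(c_0+\mu)^2$. The exponential inequality
shows that, with the required probability, this stop does not occur and
(\ref{cl4}) holds.
\end{proof}

\begin{proof}[Proof of theorem \ref{thm5}]
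On the network with nodes $A\cup\{\partial\}$ define the energy and the
effective resistance by
\begin{equation}
\mathcal{E}_A(f)=\sum_{\{x,y\}}c_A(x,y)(f_x-f_y)^2,\qquad
\mathcal{R}_A(x,y)=\sup_f\frac{(f_x-f_y)^2}{\mathcal{E}_A(f)}.
\notag
\end{equation}
Effective resistance satisfies the triangle inequality, and
\begin{equation}\label{3.10}
c_A(x,y)\le1/\mathcal{R}_A(x,y)\le\sum_{y'\ne x}c_A(x,y').
\end{equation}

Let $|A|\le k_*+2$, and suppose that we close a block $d\in A$ which satisfies
(\ref{open1}) and has $\kappa\ge b^{\varepsilon/2}$. The form
$\min_{f_d}\mathcal{E}_A(f)$ has conductances $c(x,y)+c(d,x)c(d,y)/\kappa$, and
gives the same resistances between the other nodes as $\mathcal{E}_A$. Also,
\begin{equation}
\min(c(d,x),c(d,y))(f_x-f_y)^2\le2c(d,x)(f_x-f_d)^2+2c(d,y)(f_y-f_d)^2.
\notag
\end{equation}
Hence (\ref{cl4}) gives
$\mathcal{E}_{A\setminus\{d\}}=(1+O(\theta|A|))\min_{f_d}\mathcal{E}_A$. By
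(\ref{par1}), $\theta k_*^2\to0$. So, outside an event whose probability is
smaller than any power of $1/b$,
\begin{equation}\label{3.11}
\mathcal{R}_{A\setminus\{d\}}(x,y)\le(1+1/k_*)\mathcal{R}_A(x,y),
\qquad x,y\neq d.
\end{equation}

For each $a'\ne a$ we build a binary tree of triples $(A;x,y)$, with root
$(\{a,a'\};a,a')$. A triple with $|x-y|=1$ is a leaf. Any other triple has the
children $(A\cup\{d\};x,d)$ and $(A\cup\{d\};d,y)$, where
$d=\lfloor(x+y)/2\rfloor$. These trees have depth at most $k_*$, and together
they have $O(n^2)$ vertices. We may therefore assume (\ref{open1}) and
(\ref{open2}) for all sets $A$ that occur, and the conclusions of theorem
\ref{thm4} whenever $\kappa\ge b^{\varepsilon/2}$. We claim that a triple of
height $j$ satisfies
\begin{equation}\label{3.12}
\mathcal{R}_A(x,y)\le(1+1/k_*)^j\frac{|x-y|}{c\gamma^6w}\le b^{-\varepsilon/2}.
\end{equation}
The second inequality holds by (\ref{par1}). This is where we use
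$v\le b^{3/2-\varepsilon}$. For leaves the first inequality is (\ref{open2}).
If it holds for the two children of a triple, then the block $d$ has
$\kappa\ge b^{\varepsilon/2}$ by (\ref{3.10}). The triangle inequality and
(\ref{3.11}) then give it for the parent. This proves (\ref{3.12}).

Suppose that $c_{\{a,a'\}}(a',\partial)\ge b^{\varepsilon/4}$ for some $a'$.
Then $\mathcal{R}_{\{a,a'\}}(a,\partial)\le2b^{-\varepsilon/4}$. Closing $a'$ we
get $c_{\{a\}}(a,\partial)\ge b^{\varepsilon/4}/4$, which is more than we need.
In the remaining case the edge from $a'$ to $a$ carries a fraction $1-o(1)$ of
the total conductance of $a'$, for every $a'\neq a$, by (\ref{3.10}) and
(\ref{3.12}). So (\ref{cl3}) gives
\begin{equation}
v^2\rho_a\|P_aG_{\{a\}}P_{a'}\|_2^2\ge(1-o(1))\rho_{a'}.
\notag
\end{equation}
For $a'=a$, (\ref{ward}) shows that the left side equals
$\im\Tr P_aG_{\{a\}}-c_{\{a\}}(a,\partial)/(v^2\rho_a)$. We multiply by $\eta$
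and sum over $a'$. Since $v^2\rho_a\to\infty$ and $\sum\rho_{a'}\to\pi$, the
theorem follows.
\end{proof}

\section{Ergodicity of the eigenvectors}

Let $\tau$ be as in theorem \ref{thm4}. Let $H'$ be obtained from $H$ by
replacing $P_aVP_a$ with a $\mathrm{GOE}(\tau)$ matrix, independent of the other
entries. Let $\lambda_\alpha$ and $u_\alpha$ be its eigenvalues and real
orthonormal eigenvectors. Put
\begin{equation}
p_a=\rho_a/\pi,\qquad R(z)=p_a^{-1}P_a(H'-z)^{-1}P_a,\qquad
Q_{\alpha\beta}=p_a^{-1}\langle u_\alpha,P_au_\beta\rangle.
\notag
\end{equation}
Let $z$ be bounded, with $\eta=\im z$ a large constant. We apply theorem
\ref{thm4} with $A=\{a\}$, and use theorem \ref{thm5} to bound $\kappa$. With
probability at least $1-C\exp(-\eta^{1/30})-o(1)$ we get
\begin{gather}
\Tr R(z)=\pi m_a/\rho_a+O(\eta^{-1/8}),\qquad \|R(z)\|_2^2\le4/\eta,
\label{4.1}\\
\|\im R(z)\|_2^2\le(1+C\eta^{-1/8})\pi/(2\eta),\label{4.2}\\
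\Tr\im(H'-z)^{-1}=(1+O(\eta^{-1/8}))\Tr\im(H-z)^{-1}.\label{4.3}
\end{gather}
For (\ref{4.3}) we use (\ref{cl4}) with $x=y=\partial$, once with $\tau$ and
once with $v^2$. It shows that both traces equal
$(1+O(\theta))\eta^{-1}[c(\partial,\partial)+c(a,\partial)]$.

\begin{lemma}\label{lemQE}
Fix $M\ge1$. Let $D_{a,k}=\sum(Q_{\alpha\beta}-\delta_{\alpha\beta})^2$, where
the sum is over all $\lambda_\alpha,\lambda_\beta\in[k-M,k+M]$. For every
sufficiently large integer $\eta\ge M$,
\begin{equation}
\limsup_{b\to\infty}\max_{|a|\le n}\frac1{2\eta+1}\sum_{k=-\eta}^{\eta}
\E\min(1,D_{a,k})\le CM\eta^{-1/16}.
\notag
\end{equation}
\end{lemma}

\begin{proof}
Let $\vartheta=\eta^{-1/16}$ and $\tilde\eta=(1+\vartheta)\eta$. Put
$\varphi(x)=\eta/(x^2+\eta^2)$, and define $\tilde\varphi$ in the same way with
$\tilde\eta$. Then
\begin{equation}\label{4.4}
\frac{\tilde\eta\varphi-\eta\tilde\varphi}{\tilde\eta^2-\eta^2}
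=\varphi\tilde\varphi=(1+O(\vartheta))\varphi^2.
\end{equation}
Let $\mathcal{G}$ be the event that (\ref{4.1})--(\ref{4.3}) hold at $\ii\eta$
and $\ii\tilde\eta$. For large $b$ its probability is at least $1-\vartheta$.
Write $\varphi_\alpha=\varphi(\lambda_\alpha)$. On $\mathcal{G}$, (\ref{4.2})
says that $\sum\varphi_\alpha\varphi_\beta Q_{\alpha\beta}^2
\le(1+C\vartheta)\pi/(2\eta)$. From (\ref{4.1}), (\ref{4.3}) and (\ref{4.4}) we
get
\begin{equation}
\sum\varphi_\alpha^2Q_{\alpha\alpha}=(1+O(\vartheta))\frac\pi{2\eta},\qquad
\sum\varphi_\alpha^2\le(1+C\vartheta)Z,
\notag
\end{equation}
where $Z=\Tr(\varphi\tilde\varphi)(H)+C\vartheta\eta^{-1}\Tr\varphi(H)\ge0$. By
(\ref{2.2}), $\E Z\le(1+C\vartheta)\pi/(2\eta)$. Expanding the square we find
\begin{equation}
\E\,1_{\mathcal{G}}\sum_{\alpha,\beta}\varphi_\alpha\varphi_\beta
(Q_{\alpha\beta}-\delta_{\alpha\beta})^2\le C\vartheta/\eta.
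\notag
\end{equation}
Now $\varphi\ge1/(5\eta)$ on $[-2\eta,2\eta]$, and each pair $\alpha,\beta$
occurs in at most $2M+1$ of the sums $D_{a,k}$. This gives the lemma.
\end{proof}

\begin{proof}[Proof of theorem \ref{thm2}]
Take $H'=H$, and $M$ with $I\subseteq[-M,M]$. Since $\sum p_a\to1$, the lemma
gives integers $k=k(b)$, $|k|\le\eta$, with
\begin{equation}
\limsup_{b\to\infty}\E\sum_ap_a\min(1,D_{a,k}^{1/2})\le CM^{1/2}\eta^{-1/32}.
\notag
\end{equation}
For every normalized eigenvector $u$ with eigenvalue in $k+I$, the sum under
the expectation bounds $\sum_a(p_a-\|P_au\|^2)_+$. As $\|u\|=1$, twice this sum
also bounds, up to $o(1)$, the sum of $|p_a-\|P_au\|^2|$ over $|a|\le n$ and
the mass of $u$ outside these blocks. By the last statement of theorem
\ref{thm3}, the measure with masses $p_a$ at the points $aw/\ell$ converges to
the semicircle law, and $w/\ell\to0$. Finally we shift by $k$, which is
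$o(\ell)$, and let $\eta\to\infty$.
\end{proof}

\section{Proof of the universality theorem}

We will use the following form of \cite[Theorem 2.2]{LSY}. Let $\Lambda_N$ be
deterministic diagonal $N\times N$ matrices of bounded norm, and let
$m_N(z)=N^{-1}\Tr(\Lambda_N-z)^{-1}$. Suppose that
$c\le\im m_N(E+\ii\eta)\le C$ for $|E|\le G$ and $g\le\eta\le10$. Suppose also
that $g\ge N^{\sigma-1}$, $G\le N^{-\sigma}$ and
$gN^\sigma\le t\le N^{-\sigma}G^2$ for some fixed $\sigma>0$. Let $\varrho_t$
be the density whose Stieltjes transform solves $m(z)=m_N(z+tm(z))$, and let
$|E|\le G/2$. Then all correlation functions of the eigenvalues of
$\Lambda_N+\mathrm{GOE}(t/N)$, centred at $E$ and multiplied by $N\varrho_t(E)$,
converge vaguely to those of the GOE sine process. Since that process is
determined by its correlation functions, we also have convergence in
distribution.

\begin{proof}[Proof of theorem \ref{thm1}]
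Fix energies $E_1<\dots<E_l$. It is enough to find the limiting joint law of
the numbers of eigenvalues between them. Let $T$ be a large constant, and put
\begin{equation}
M=T^{100},\qquad P=P_0,\qquad p=p_0,\qquad \tau=v^2-T/p^2.
\notag
\end{equation}
By (\ref{par2}) this $\tau$ is allowed in theorem \ref{thm4}. We can write
$H=H'+W_T/p$, with $H'$ as in section 4 and an independent Brownian motion
$W_t$ on $B_0$. In this proof an event has {\it high probability} if its
probability tends to one when first $b\to\infty$ and then $T\to\infty$. The
symbol $o(1)$ refers to the same limit.

Lemma \ref{lemQE}, with $\eta$ large in terms of $T$, gives integers $k$,
bounded as $b\to\infty$, such that $D_{0,k}\le M^{-2}$ with high probability.
We subtract $k$ from $H$ and $H'$. This does not change the law of the spectrum
of $H$. Let $\Lambda$ be the diagonal matrix formed by the $N$ eigenvalues of
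$H'$ in $[-M,M]$, and let $\Phi$ have the corresponding columns
$p^{-1/2}Pu_\alpha$. With high probability
\begin{equation}\label{5.1}
\|\Phi^\tp\Phi-I\|_2\le1/M,
\end{equation}
and (\ref{4.1}), where now $\pi m_0/\rho_0=\ii\pi$, holds at $\ii\sqrt M$, at
$\ii M$, and at $x+\ii\sqrt T$ for all integers $|x|\le M$. We condition on such
an $H'$. From (\ref{4.1}) at $\ii M$,
\begin{equation}\label{5.2}
\sum_{|\lambda_\beta|>M}Q_{\beta\beta}/\lambda_\beta^2\le C/M.
\end{equation}
Let $s(z)=\Tr(\Lambda-z)^{-1}$. By (\ref{4.1}), (\ref{5.1}), (\ref{5.2}) and
Harnack's inequality,
\begin{equation}\label{5.3}
\im s(x+\ii\sqrt T)=\pi+o(1)\quad\text{for }|x|\le M/2,
\end{equation}
and $\im s(x+\ii\sqrt T)\le C$ for all real $x$. In particular $N$ is comparable
to $M$, and $\Lambda$ has at most $Cx$ eigenvalues in $[-x,x]$ if $x\ge\sqrt T$.

{\it Step 1: a finite matrix.} The matrix $O=\Phi(\Phi^\tp\Phi)^{-1/2}$ has
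orthonormal columns, so $\tilde W=O^\tp W_TO$ is an $N\times N$
$\mathrm{GOE}(T)$ matrix. Put $\tilde H=\Lambda+\tilde W$. We claim that the
spectrum of $\tilde H-x$ converges to the GOE sine process as $T\to\infty$,
uniformly in $|x|\le T^2$ and in the conditioning.

Apply the theorem quoted above to $\Lambda/N$, with $t=T/N$, $g=\sqrt T/N$ and
$G=N^{-1/4}$. Here $m_N(z)=s(Nz)$, and the hypothesis follows from (\ref{5.3})
by Poisson's formula. It remains to check that $\varrho_t(x/N)\to1$. We have
$\pi\varrho_t(x/N)=\im s(\zeta)$, where $\zeta=x+Ts(\zeta)$. The imaginary part
of the defining equation gives $T\sum|\lambda_\alpha-\zeta|^{-2}\le1$. This
implies $|\zeta-x|\le\sqrt{NT}$ by the Cauchy-Schwarz inequality, and
$\im\zeta>\sqrt T$ by (\ref{5.3}). Poisson's formula now gives
$\im s(\zeta)=\pi+o(1)$.

{\it Step 2: the remaining eigenvalues.} Let
$R^\perp(z)=R(z)-\Phi(\Lambda-z)^{-1}\Phi^\tp$ and $r=\Tr R^\perp(0)$. Let $E$ be
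one of the $E_j$, and put $R_0=R^\perp(E)$. By (\ref{5.2}),
$\|R_0-R^\perp(\ii\sqrt M)\|_1\le CM^{-1/2}$. Using (\ref{4.1}) at $\ii\sqrt M$
and the bound on the number of eigenvalues of $\Lambda$, we obtain
\begin{equation}
\|R_0\|_2\le CM^{-1/4},\qquad |\Tr R_0-r|\le C/M,\qquad |r|\le C\log M.
\notag
\end{equation}
Let $H_t^\perp$ be the compression of $H'+W_t/p$ to the span of the $u_\beta$
with $|\lambda_\beta|>M$. Then $H_t^\perp-E$ is invertible exactly when
$I+R_0W_t$ is. In that case put
\begin{equation}
R_t=(I+R_0W_t)^{-1}R_0,\qquad X_t=(I+R_0W_t)^{-1}\Phi.
\notag
\end{equation}
The Schur complement of $H_t^\perp-E$ in $H'+W_t/p-E$ is
$S_t=\Lambda-E+\Phi^\tp W_tX_t$. With $\Delta=\Tr R+R$, It\^o's formula gives
\begin{gather}
dR=-R\,dW\,R+R\Delta R\,dt,\qquad dX=-R\,dW\,X+R\Delta X\,dt,\notag\\
dS=X^\tp dW\,X-X^\tp\Delta X\,dt.\label{5.4}
\end{gather}

Stop when $\|R_t\|_2$ or $|\Tr R_t-r|$ reaches $T^{-20}$. Until then $R_t$, in
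the Hilbert-Schmidt norm, and $\Tr R_t$ have drift $O(T^{-40}\log M)$ and rate
of quadratic variation $O(T^{-80})$. By Doob's inequality, with high
probability we do not stop before time $T$. Since $(I+R_0W_t)^{-1}=I-R_tW_t$,
no eigenvalue of $H_t^\perp$ then reaches any of the $E_j$. By continuity
$H_T^\perp$ has no spectrum in $[E_1,E_l]$.

For the stopped process, the inequalities of Burkholder and Gronwall show that
each column of $X_t-\Phi$ is $O(T^{-19}\log M)$ in $L^4$. We insert this into
(\ref{5.4}) and use (\ref{5.1}). On the event that we do not stop,
\begin{equation}\label{5.5}
S_T=\tilde H-E'+\Xi,\qquad E'=E+Tr,
\end{equation}
where each entry of $\Xi$, restricted to this event, has $L^2$ norm at most
$T^{-17}$.

{\it Step 3: counting.} Let $\Omega=(\Lambda^2+T^4)^{1/4}$. Then
$\|\Omega^{-1}\|\le1/T$ and $\|\Omega^{-1}\|_2^2\le C\log M$. A second moment
bound on the Hilbert-Schmidt norm shows that, with high probability,
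\begin{equation}\label{5.6}
\|\Omega^{-1}\Xi\Omega^{-1}\|\le T^{-16}.
\end{equation}
By Chevet's inequality,
$\E\|\Omega^{-1}\tilde W\Omega^{-1}\|\le
C\sqrt T\|\Omega^{-1}\|\|\Omega^{-1}\|_2=o(1)$. Put $\zeta=\ii T^2$. Since
$\Omega^{-1}(\Lambda-\zeta)\Omega^{-1}$ is unitary, we get
$\|\Omega(\tilde H-\zeta)^{-1}\Omega\|\le2$ with high probability. By step 1,
with high probability $\tilde H$ has no eigenvalue within $1/T$ of $E'$. The
identity
\begin{equation}
\frac1{x-E'}=\frac1{x-\zeta}+\frac{E'-\zeta}{(x-\zeta)^2}
+\frac{(E'-\zeta)^2}{(x-\zeta)^2(x-E')}
\notag
\end{equation}
then gives $\|\Omega(\tilde H-E')^{-1}\Omega\|\le CT^3$. By (\ref{5.6}) the
matrix $\tilde H-E'+h\Xi$ is invertible for $0\le h\le1$. Hence $S_T$ and
$\tilde H-E'$ have the same number of negative eigenvalues.

As a function of $E\in[E_1,E_l]$ the Schur complement $S_T$ is continuous and
strictly decreasing, and its kernel has the dimension of $\ker(H-E)$. So with
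high probability $H$ has as many eigenvalues between $E_j$ and $E_{j+1}$ as
$\tilde H-Tr$ has, for each $j$. The number $r$ depends only on $H'$, and
$|Tr|\le T^2$. Step 1 now completes the proof.
\end{proof}

\section{Proof of the theorem on open blocks}

\subsection{The main argument}

We prove theorem \ref{thm3} by adding a rather strong absorption, computing in
its presence, and removing it again. Put $h=v\sqrt w$, so that
$\sqrt w/v=w/h$. There are two cases.

(I) $v\ge\sqrt b(\log b)^{3/4}$. Here $w$ is comparable to $b$, and $h$ to
$\ell$. We put $\mu=\min(v/\sqrt b,b^{1/100})$ and $L=\mu^{5/3}$, and let $J$ be
a finite union of consecutive blocks, to be chosen.

(II) $v<\sqrt b(\log b)^{3/4}$. Here $w\le h\le Cw\log b$. We put $L=w^{1/100}$
and $J=\mathbb{Z}$.

In both cases $\log b\ll L\le w^{1/50}$. Let $y=h/L$ and let $\Pi$ be the
projection onto $J$. Let $\bG$ be the resolvent with $z$ replaced by
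$z+\ii y\Pi$, in which only the blocks of $A$ outside $J$ are open. Then
$\|\Pi\bG\Pi\|\le1/y$. In this section $\E$ is the expectation over the entries
of $V$ in $J\times J$. We put
\begin{equation}
g_i=\E\bG_{ii},\qquad \tilde m_a=\sum_{i\in B_a}g_i.
\notag
\end{equation}
We write $O_*(\cdot)$ for a bound that holds in $L^q$ for every finite $q$. We
will use Gaussian integration by parts, and the Gaussian Poincar\'e inequality
$\|f-\E f\|_{L^q}\le C_qv\|\nabla f\|_{L^q}$. The gradient of $\Tr X\bG$ has
length at most $2\|\Pi\bG X\bG\Pi\|_2$.

{\it Step 1: the equation for $g$.} If $[i-b,i+b]\subseteq J$, integration by
parts gives
\begin{equation}\label{6.1}
(i-z-\ii y)g_i-v^2\sum_{|j-i|\le b}\E(\bG_{ii}\bG_{jj}+\bG_{ij}^2)=1.
\end{equation}
The terms $\bG_{ij}^2$ contribute at most $v^2/y^2=L^2/w$. The standard
deviation of $\bG_{ii}$ is at most $Cv/y^2$. That of $\sum_j\bG_{jj}$ is at most
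$Cv\sqrt b/y^2$ in case (I). In case (II) it is at most $Cvy^{-3/2}$, because
$\E\|\bG\|_2^2\le C/y$ by (\ref{2.2}). Hence in both cases
\begin{equation}\label{6.2}
g_i\Big(i-z-\ii y-v^2\sum_{|j-i|\le b}g_j\Big)=1+O(L^4/w).
\end{equation}

{\it Step 2: opening blocks in $J$.} This is a subordination argument of the
kind used in \cite{PV}. Let $A'$ be a set of $O(\log b)$ blocks in $J$. Let
$\tG$ be obtained from $\bG$ by opening them, with $\tilde m_a$ in the place of
$m_a$. Let $\E'$ be the expectation over $P_aVP_a$, $a\in A'$. The resolvent
identity and integration by parts give
\begin{equation}
\tG-\E'\bG=v^2\sum_{a\in A'}\tG P_a\,
\E'\big[(\tilde m_a-\Tr P_a\bG-P_a\bG P_a)P_a\bG\big].
\notag
\end{equation}
Since $\Tr P_a\bG=\tilde m_a+O_*(L^2/h)$, it follows that
\begin{equation}\label{6.3}
\|\Pi(\tG-\E'\bG)\Pi\|_1=O_*(L^5/h).
\end{equation}
For neighbouring blocks in $J$ let $U=P_{a+1}VP_a$. Then $\|U\|=O_*(h)$, and
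$\|U\|_2\le2vw$ except with exponentially small probability. Integration by
parts and the Poincar\'e inequality give
$\Tr U\bG=-v^2\tilde m_a\tilde m_{a+1}+O_*(L^4)$. Thus, for all blocks in $J$,
\begin{equation}\label{6.4}
\Tr P_a\tG=\tilde m_a+O_*(L^5/h),\qquad
\Tr U\tG=-v^2\tilde m_a\tilde m_{a+1}+O_*(L^5).
\end{equation}
If $A'=\{a\}$, then $|\Tr P_a\tG|\le w/(v^2\im\tilde m_a)$ by (\ref{ward}).
Together with (\ref{6.4}) this shows that
\begin{equation}\label{6.5}
\im\tilde m_a\le2w/h\quad\text{for every block in }J.
\end{equation}

{\it Step 3: removing the absorption.} From now on $A'$ consists of the blocks
of $A$ that lie in $J$. Suppose that $\rho_a\ge\gamma w/h$, $\gamma=b^{-o(1)}$,
and that
\begin{equation}\label{6.6}
|\tilde m_a-m_a|\le\delta_0\rho_a\quad(a\in A'),\qquad
y\log b\,\Tr\Pi\im\tG\le\delta_0^2w,
\end{equation}
where $\delta_0\ge w^{-1/2}$ and $\delta_0\gamma^{-6}\log^2n\to0$. Let
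$\Gamma=\sum_{a\in A'}Y_a$. We pass from $\Gamma^{1/2}\tG\Gamma^{1/2}$ to
$\Gamma^{1/2}G_A\Gamma^{1/2}$ in two moves. First we remove $\ii y\Pi$. By lemma
\ref{lemrem} below the change has trace norm $O(\delta_0^2w)$, and by
(\ref{ward}) it has norm $O(1)$. Then we replace $\tilde m_a$ by $m_a$. By the
resolvent identity and (\ref{ward}) this change has norm $O(\delta_0)$. So each
$w\times w$ block of the total change has Hilbert-Schmidt norm
$O(\delta_0\sqrt w)$. With (\ref{6.4}) we get, for blocks in $A'$,
\begin{gather}
|\Tr P_aG_A-m_a|\le C\delta_0\gamma^{-2}\rho_a,\notag\\
c_A(a,a+1)^{1/2}\ge v^2\sqrt{\rho_a\rho_{a+1}}\,
\frac{|\Tr U\tG|}{\|U\|_2}-C\delta_0\sqrt w\ge c\gamma^3\sqrt w,\notag
\end{gather}
outside an event whose probability is smaller than any power of $1/b$. These
are (\ref{open1}) and (\ref{open2}), with $\delta=C\delta_0\gamma^{-2}$. It
remains to choose $n$ and $m_a$, and to verify (\ref{par1}), (\ref{par2}) and
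(\ref{6.6}).

{\it Step 4: case (I).} Fix $\varkappa\in(0,1)$ for the moment, and put
\begin{equation}
n=\lfloor(2-\varkappa)\ell/w\rfloor,\qquad
m_a=(w/\ell)\,m_{sc}(-aw/\ell),\qquad \delta_0=\mu^{-1/10}.
\notag
\end{equation}
Then $\gamma$ can be taken to depend on $\varkappa$ only. Moreover
$n\le Cv/\sqrt b\le Cwb^{-\varepsilon}$ and $\log n=O(\log\mu)$. Let
$D=\lceil\log^2\mu\rceil$. Given a block of $A$, we choose $J$ centred at this
block and consisting of $O(\log^3\mu)$ blocks, in such a way that each block of
$A'$ is at least $D$ blocks away from the complement of $J$. This is possible by
the pigeonhole principle, since $|A|=O(\log\mu)$. By (\ref{6.4}), (\ref{6.5})
and $\log b\le\mu^{4/3}$,
\begin{equation}
y\log b\,\Tr\Pi\im\tG\le Cw\mu^{-1/3}\log^3\mu\le\delta_0^2w,
\notag
\end{equation}
again outside an event of superpolynomially small probability.

Let $a\in A'$ and $E=-aw/\ell$. Let $\mathsf{S}$ be the average over
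$|j-i|\le b$, and put $\hat g=\ell g$. At the sites where (\ref{6.2}) holds we
have $c/L\le|\hat g_i|\le CL$, and (\ref{6.2}) can be written as
\begin{equation}
\hat g_i=-\frac1{E+(\mathsf{S}\hat g)_i+e_i},\qquad
\im e_i\ge\frac cL,\qquad |e_i|\le\frac{C\log^3\mu}\mu.
\notag
\end{equation}
In particular $\im\hat g_i\ge cL^{-3}$ there. We apply lemma \ref{lemstab} below,
centred at $B_a$, with $D_0=\lfloor D/2\rfloor$, $\Psi=CL^5$ and
$\beta=C\mu^{-1/3}\log^6\mu$. It gives
$|\tilde m_a-m_a|\le C_\varkappa\rho_a\mu^{-1/6}\log^3\mu$, which proves
(\ref{6.6}). Finally $\re m_0=0$, and $\sum\rho_a$ tends to the integral of
$\im m_{sc}$ over $|E|\le2-\varkappa$. Letting $\varkappa\to0$ sufficiently
slowly with $b$, we obtain (\ref{par1}) and (\ref{par2}).

{\it Step 5: case (II).} Now $g_i=\int(x+i-z-\ii y)^{-1}d\nu(x)$. We define $m_a$
as the value of $\tilde m_a$ at $z=0$, and until the last paragraph of this step
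we take $z=0$. The reflection $j\mapsto-j$ shows that $\nu$ is symmetric, so
$\re m_0=0$. The integral formula gives, for any value $y\ge1$,
\begin{equation}\label{6.7}
\sum_{|j-i|\le b}\E|\bG_{jj}|\le C\log b.
\end{equation}
Put
\begin{equation}
r=\min\big(v^2\log^2b,\ v\sqrt b(\log b)^{1/8}\big),\qquad
n=\lfloor2r/w\rfloor.
\notag
\end{equation}
Then $r\gg h$ and $n\le C\log^2b$. The measure $\nu$ has second moment
$v^2(2b+2)$. Also, (\ref{6.1}) and (\ref{6.7}) with $i=0$ and with $r$ in the
place of $y$ give $\int x^2(x^2+r^2)^{-1}d\nu\le Cv^2r^{-1}\log b$. One of these
two bounds shows that $\nu([-r,r])\to1$. As $1\ll y\ll r$, it follows that
$\sum_{|a|\le n}\rho_a\to\pi$.

For $|i|\le3r$, (\ref{6.2}) and (\ref{6.7}) give $|g_i|\ge c/(v^2\log^2b)$. Divide
(\ref{6.2}) by $g_i$ and take imaginary parts. The error term is smaller than
$y$, and so
\begin{equation}\label{6.8}
\im g_i\ge\frac c{v^2\log^4b}\sum_{|j-i|\le b}\im g_j.
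\end{equation}
Divide $[-3r,3r]$ into $O((\log b)^{7/8})$ intervals whose lengths are at most
$b/2$ and comparable to $\min(b,r)$. On one of them $\sum\im g_i\ge1/\log b$. Since
$\min(b,r)\ge v^2(\log b)^{-3/2}$, (\ref{6.8}) shows that these sums differ by at
most a factor $\log^6b$ between neighbouring intervals. Hence they are all at
least $b^{-o(1)}$. Using (\ref{6.8}) once more we get $\im g_i\ge b^{-o(1)}v^{-2}$.
Thus (\ref{par2}) holds with $\gamma=b^{-o(1)}$.

We take $\delta_0=L^{-1/5}$, so that (\ref{par1}) holds. For bounded $z$ we have
$|\tilde m_a-m_a|\le|z|w/y^2\le\delta_0\rho_a$. By (\ref{2.2}) and (\ref{6.3}),
$\E\Tr\im\tG\le C$. Hence $\Tr\im\tG\le\sqrt L$ except with probability
$CL^{-1/2}=o(n^{-2})$. This gives (\ref{6.6}), and theorem \ref{thm3} is proved.
\qed

\subsection{Two lemmas}

The first lemma is deterministic. It shows that the open blocks hardly notice an
absorption which affects only a small number of states.

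\begin{lemma}\label{lemrem}
Let $G^t=(Z-\ii t\Pi)^{-1}$, $t\ge0$, where $Z^{-1}$ is a resolvent with open
blocks as above. Let $\Gamma\ge0$ be diagonal, with $-\im Z\ge\eta+\Gamma/2$. Then
\begin{equation}
\|\Gamma^{1/2}(G^y-G^0)\Gamma^{1/2}\|_1
\le2(y+\eta)\log(1+y/\eta)\Tr\Pi\im G^y.
\notag
\end{equation}
\end{lemma}

\begin{proof}
Let $f(t)=\Tr\Pi\im G^t$. By symmetry and (\ref{ward}), the $t$-derivative of
$\Gamma^{1/2}G^t\Gamma^{1/2}$ has trace norm at most
$\|\Gamma^{1/2}G^t\Pi\|_2^2\le2f(t)$. The function $\Tr\Pi\im(Z-\zeta\Pi)^{-1}$ is
positive and harmonic in the half plane $\im\zeta>-\eta$. Its Poisson
representation shows that $(t+\eta)f(t)$ is non-decreasing. So
$f(t)\le(y+\eta)f(y)/(t+\eta)$ for $t\le y$, and we integrate in $t$.
\end{proof}

The second lemma says that a solution of the equation for $g$ forgets its
boundary values. We measure distances by a function of the hyperbolic metric,
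compare \cite{FHS}.

\begin{lemma}\label{lemstab}
Let $cb\le w\le b$, $|E|\le2-\varkappa$ and $m=m_{sc}(E)$. Let $J_0$ be the union
of the blocks $B_a$ with $|a|\le D_0$. Suppose that $y_i=\im g_i>0$ and
$\psi_i=|g_i-m|^2/y_i\le\Psi$ at all sites within distance $b$ of $J_0$. Suppose
also that, for $i\in J_0$,
\begin{equation}
g_i=-\frac1{E+(\mathsf{S}g)_i+e_i},\qquad \im e_i>0,\qquad
|e_i|^2\le\beta\im e_i.
\notag
\end{equation}
If $\beta'=\beta+\Psi e^{-c_\varkappa D_0}\le1$, then
$w^{-1}\sum_{i\in B_0}|g_i-m|\le C_\varkappa\sqrt{\beta'}$.
\end{lemma}

\begin{proof}
Put $f_i=(\mathsf{S}g)_i+e_i$, $r_i=(g_i-m)/y_i$ and $r_i'=(f_i-m)/\im f_i$. Since
$m=-1/(E+m)$ and $|m|=1$, we have $g_i-m=g_im(f_i-m)$ and $y_i=|g_i|^2\im f_i$.
Hence
\begin{equation}\label{6.9}
\overline{g_i}\,r_i=mr_i',\qquad \psi_i=y_i|r_i|^2=|r_i'|^2\im f_i.
\end{equation}
The number $r_i'$ is the weighted mean of the $r_j$, with weights
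$\mathsf{S}_{ij}y_j$, and of $e_i/\im e_i$, with weight $\im e_i$. The formula for
the variance gives
\begin{equation}\label{6.10}
d_i:=\sum_j\mathsf{S}_{ij}y_j|r_j-r_i'|^2\le(\mathsf{S}\psi)_i-\psi_i+\beta.
\end{equation}

Fix a block in $J_0$ and let $\langle\cdot\rangle$ be the average over it. Put
$r^*=\langle yr\rangle/\langle y\rangle$ and
$\mathcal{V}=\langle y|r-r^*|^2\rangle$. For $i$ in the block,
\begin{equation}
d_i\ge c\big(\mathcal{V}+\langle y\rangle|r_i'-r^*|^2\big),\qquad
y_i\ge c|g_i|^2\langle y\rangle.
\notag
\end{equation}
By (\ref{6.9}), $(\overline{g_i}-m)r^*=m(r_i'-r^*)-\overline{g_i}(r_i-r^*)$, and
$|\overline{g_i}-m|\ge\im m$. We square, multiply by $\langle y\rangle$ and average
over $i$. This gives $(\im m)^2\langle y\rangle|r^*|^2\le C\langle d\rangle$, and
therefore
\begin{equation}\label{6.11}
\langle\psi\rangle=\mathcal{V}+\langle y\rangle|r^*|^2\le
C_\varkappa\langle d\rangle.
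\end{equation}

Multiply (\ref{6.10}) by $\chi_i=e^{-\vartheta|i|/w}$, where $0<\vartheta<1$, and sum
over $J_0$. Using (\ref{6.11}) and $\mathsf{S}\chi\le(1+C\vartheta)\chi$ we find
\begin{equation}
c_\varkappa\sum_{J_0}\chi_i\psi_i\le C\vartheta\sum_{J_0}\chi_i\psi_i
+Cw\big(\beta/\vartheta+\Psi e^{-\vartheta D_0}\big).
\notag
\end{equation}
If $\vartheta$ is small in terms of $\varkappa$, this shows that
$\langle\psi\rangle\le C_\varkappa\beta'$ on $B_0$. The lemma follows, since
$\langle|g-m|\rangle^2\le\langle\psi\rangle\langle y\rangle\le
\langle\psi\rangle(1+\langle|g-m|\rangle)$.
\end{proof}

\end{document}
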